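\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{asm}{Assumption}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\ual}{\underline\alpha}
\newcommand{\oal}{\overline\alpha}

\begin{document}

\title[Current fluctuations of disordered TASEP]{Current fluctuations of the totally asymmetric simple exclusion process with site disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the totally asymmetric simple exclusion process on $\Z$ with i.i.d.\ jump rates attached to the sites, started from evenly spaced particles. At every density where the flux is below its maximum, the fluctuations of the current are given to leading order by a function of the environment alone. Their size is $t^{1/2}$ times a slowly varying factor. The limit is a Brownian motion when the flux is differentiable at the given density, and otherwise a Brownian extremum over the range of characteristic speeds. Fluctuations about the quenched mean are of smaller order. The proof needs neither invariant measures nor curvature of the flux.
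\end{abstract}

\maketitle

\section{Introduction}

We ask how frozen spatial disorder changes the fluctuations of the current in a driven system of interacting particles. The model is the totally asymmetric simple exclusion process (TASEP) in which every site has its own random jump rate. Its hydrodynamic limit has been known since 1999 \cite{Sep99}. There is no formula for its invariant measures or its flux. To our knowledge, neither a limit law for its current nor the exponent of the fluctuations has been established for any nondegenerate law of the rates.

We determine both, at all densities off the plateau on which the flux is maximal. The answer has two levels. The quenched mean of the current fluctuates on a scale $\sigma_t=t^{1/2+o(1)}$, and is governed by a process $Z$ that depends only on the environment and converges to Brownian motion. The dynamics contributes only $o(\sigma_t)$. One point is left open: we prove that $\sigma_t^2/t$ is slowly varying and bounded below, but not that it converges.

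The plan comes from Peterson and Sepp\"al\"ainen \cite{PS}, who studied independent walks in a common random environment. They showed that the leading fluctuation of the current is a multiple of an environment-dependent correction, namely the centered quenched mean of the time a walk needs to cross an interval. We use the same correction, with the crossing time of a lone walk replaced by that of a particle in a steady stream of particles.

For a lone walk, mean crossing times add exactly over adjacent intervals. With exclusion they do not. The main work is to show that for intervals of length $n$ the error is $o(\sqrt n)$. The standard treatment of such errors in percolation models gives $\sqrt n$ times a positive power of $\log n$, which is too large here. We gain the missing factor from a subdiffusive concentration bound and a path crossing argument. The latter shows, whatever the shape of the flux, that only a polylogarithmic number of crossing points need to be examined.

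Without disorder the current from a flat initial state has fluctuations of order $t^{1/3}$, with limits from random matrix theory \cite{BFPS}. Our results show that off the plateau any amount of site disorder changes this exponent under the averaged law.

\subsection*{Literature}
Site-disordered TASEP was studied by nonrigorous methods in \cite{TB,Krug}. Tripathy and Barma \cite{TB} conjectured that the role of disorder is decided by whether the characteristic speed vanishes. Hydrodynamics was proved in \cite{Sep99} and extended in \cite{BGRS}. Bahadoran and Bodineau \cite{BB} proved that the plateau has positive length for dilute disorder, under a tail condition. Mixing times with partially asymmetric site disorder are treated in \cite{LY}. When the rates are attached to particles there are product invariant measures and more is known; see \cite{GKS,MPW}. Gaussian fluctuations caused by disorder were found in an exactly solvable growth model in \cite{GTW}.

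Several of our tools come from first-passage percolation. The concentration bound adapts the averaging method of Benjamini, Kalai and Schramm \cite{BKS}; exponential versions are in \cite{BR,DHS}. For errors in additivity see \cite{Alex,Tess}. The exchange of crossing paths goes back to \cite{AW}. A central limit theorem is derived from approximate additivity in \cite{CD}, for thin cylinders. Our lower bound on the variance is of the type in \cite{WA}.

\subsection*{Organization of the paper}
Section \ref{s:results} contains the model and the theorems. Section \ref{s:lpp} sets up last-passage percolation and its basic estimates. The correction $Z$ is studied in Section \ref{s:mean} and the current in Section \ref{s:current}. The concentration bound is proved in the Appendix.

\section{Description of the model and main results}\label{s:results}

An environment is a sequence $\omega\in(0,1]^\Z$. Given $\omega$, each site of $\Z$ holds at most one particle, and a particle at $x$ jumps to $x+1$ at rate $\omega_x$ if $x+1$ is vacant. Write $P$ for the law of $\omega$, $P_\omega$ for the quenched law of the process, and $\PP=\int P_\omega\,P(d\omega)$ for the averaged law. The expectations are $E_P$, $E_\omega$ and $\EE$. The current $J_t$ is the number of jumps from $0$ to $1$ during $[0,t]$. Put $s_x=1/\omega_x$.

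\begin{asm}\label{a:env}
The variables $\omega_x$ are i.i.d.\ and not almost surely constant, and $b:=\operatorname{ess\,sup}s_0<\infty$.
\end{asm}

\begin{asm}\label{a:init}
The initial positions $\cdots<X_2<X_1\le0<X_0<\cdots$ are deterministic, and $\sup_j|X_j+j/\rho|<\infty$ for some $\rho\in(0,1)$.
\end{asm}

By \cite{Sep99} there is a deterministic concave function $f$, the flux, such that $J_t/t\to f(\rho)$ in probability. Exchanging particles with holes and reflecting space gives $f(\rho)=f(1-\rho)$, and reduces every question about $J_t$ to the case $\rho\le1/2$. The maximum of $f$ is $1/(4b)$ \cite{BB}. The \emph{plateau} is the interval on which it is attained. Up to the symmetry, the next assumption says that $\rho$ is off the plateau.

\begin{asm}\label{a:dens}
$\rho<1/2$ and $f(\rho)<1/(4b)$.
\end{asm}

To describe the correction, fix $\lambda>4b$ and a finite interval $I\subset\Z$. Run the process on $I$ alone. Let a new particle join a queue at the left end every $\lambda$ units of time, and let particles leave freely at the right end. Let $F_I(\omega)$ be the quenched mean, in the steady state, of the time from the arrival of a particle to its departure. Formula \eqref{e:AF} below serves as the definition. The limit $\Lambda=\Lambda(\lambda)=\lim_n n^{-1}E_PF_{[1,n]}$ exists. Set
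\[
Z_I=F_I-|I|\Lambda,\qquad Z_m=Z_{[1-m,0]},\qquad Z_0=0,\qquad \sigma_t^2=\Var_P Z_{\lfloor t\rfloor}.
\]
Let $B$ denote a standard Brownian motion.

\begin{theorem}\label{t:Z}
Let Assumption \ref{a:env} hold and let $\lambda>4b$. Then for large $n$
\begin{equation}\label{e:sigma}
n\Var_P(s_0)\le\sigma_n^2\le Cn\log n\,(\log\log n)^2,
\end{equation}
and $\sigma_{nt}^2/\sigma_n^2\to t$ for every $t>0$. Under $P$, the process $(Z_{\lfloor nt\rfloor}/\sigma_n)_{t\ge0}$ converges weakly to $B$ in the Skorokhod space.
\end{theorem}

For the current we take $\lambda=1/f(\rho)$, and it turns out that $\Lambda=\rho\lambda$. The one-sided derivatives $v_1=f'(\rho+)\le v_2=f'(\rho-)$ are the extreme characteristic speeds. Write
\[
Z^*(u,u')=\max\{Z_m:\lfloor u\rfloor\le m\le\lfloor u'\rfloor\}.
\]

\begin{theorem}\label{t:J}
Let Assumptions \ref{a:env}--\ref{a:dens} hold and let $\lambda=1/f(\rho)$. Then $v_1>0$ and
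\[
\lim_{t\to\infty}\frac1{\sigma_t^{2}}\,\EE\Big[\big(J_t-f(\rho)t+f(\rho)Z^*(v_1t,v_2t)\big)^2\Big]=0 .
\]
\end{theorem}

Since $Z^*$ depends only on $\omega$, the two theorems immediately give the following.

\begin{cor}
Under Assumptions \ref{a:env}--\ref{a:dens}, $E_P\Var_\omega(J_t)=o(\sigma_t^2)$. The finite-dimensional distributions of each of the processes
\[
t\mapsto\frac{J_{nt}-f(\rho)nt}{f(\rho)\sigma_n},\qquad t\mapsto\frac{E_\omega J_{nt}-f(\rho)nt}{f(\rho)\sigma_n}
\]
converge under $\PP$ to those of $t\mapsto-\max_{v_1t\le u\le v_2t}B(u)$. If $f$ is differentiable at $\rho$, the limit is a Brownian motion with variance $f'(\rho)t$, and $\Var_\PP(J_t)\sim f(\rho)^2f'(\rho)\sigma_t^2$.
\end{cor}

By concavity, the Gaussian case covers all but countably many densities off the plateau.

\begin{rem}
In the formal limit $\lambda=\infty$ particles never meet and $F_I=\sum_{x\in I}s_x$. Then $Z$ is the correction of \cite{PS} for a walk that only steps to the right, up to a constant factor. For finite $\lambda$ we expect that $\sigma_t^2/t$ converges and that the quenched fluctuations have order $t^{1/3}$. We prove neither statement.
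\end{rem}

\section{Last-passage percolation and basic estimates}\label{s:lpp}

Let $\xi_z$, $z\in\Z^2$, be independent exponential variables of mean one, also under $P_\omega$. The vertex $z=(x,j)$ lies in \emph{column} $x$ at \emph{height} $j$ and has weight $s_x\xi_z$. A \emph{path} is a finite sequence of vertices with \emph{forward} steps $(1,0)$ and \emph{backward} steps $(-1,1)$. For a path $\gamma$ from column $a$ to column $d$, let $m(\gamma)=d-a+1$, which may be negative. Let $k(\gamma)$ be its number of backward steps, that is, its gain in height. The path has $m+2k$ vertices. Let $G(\gamma)$ be the sum of their weights, and put
\[
W^\theta(\gamma)=G(\gamma)-\theta k(\gamma).
\]
The quantities $m$, $k$ and $W^\theta$ add when paths are joined by a forward step. They are $0$ for the empty path.

A path \emph{crosses} $I=[a,d]$ if it starts in column $a$, ends in column $d$, and uses only columns in $I$. Define
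\begin{equation}\label{e:AF}
A_I^\theta(y)=\sup\{W^\theta(\gamma):\gamma\text{ crosses $I$ and ends at }(d,y)\},\qquad F_I^\theta=E_\omega A_I^\theta(0).
\end{equation}
Under $P_\omega$ the sequence $A^\theta_I(y)$ is stationary in $y$. It is the sequence of sojourn times in the queue of Section \ref{s:results}. We drop the superscript when $\theta=\lambda$.

Fix $\lambda>4b$, and choose $\delta_0>0$ and $\beta$ with
\[
2(b+\delta_0)<\beta,\qquad c_1:=\lambda-2\delta_0-2\beta>0 .
\]
Throughout, $\theta\in[\lambda-2\delta_0,\lambda+2\delta_0]$. An environment is \emph{admissible} if $1\le s_x\le b+\delta_0$ for all $x$. Lemmas \ref{l:linear} and \ref{l:crude} hold uniformly over admissible environments. The constants $c,C>0$ may change from line to line. In Sections \ref{s:lpp} and \ref{s:mean} they can be chosen uniformly for $\lambda$ in compact subsets of $(4b,\infty)$. The integer $n$ is large, and a probability is \emph{negligible} if it is $O(n^{-p})$ for every $p$.

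Write $\xi_z=|g_z|^2/2$ with independent standard Gaussian vectors $g_z\in\mathbb R^2$. If $G^*$ is the maximum of $G$ over a finite family of paths, then $\sqrt{G^*}$ is a maximum of Euclidean seminorms of $g$, and is Lipschitz with constant $\sqrt{(b+\delta_0)/2}$. Gaussian concentration gives
\begin{equation}\label{e:gauss}
P_\omega\big(|\sqrt{G^*}-E_\omega\sqrt{G^*}|>u\big)\le2e^{-u^2/(b+\delta_0)}.
\end{equation}

\begin{lem}\label{l:linear}
Fix a vertex $z$ and $u\ge0$. With $P_\omega$-probability at least $1-Ce^{-cu}$, every path that starts or ends at $z$ satisfies
\begin{equation}\label{e:linear}
G\le\beta(m+2k)+u,\qquad\text{and hence}\qquad W^\theta\le\beta m-c_1k+u .
\end{equation}
\end{lem}

\begin{proof}
In the coordinates $(x+j,j)$, the paths between two given vertices are the up-right paths across a $p\times q$ rectangle, and each has $l=p+q-1$ vertices. For mean one exponential weights the limit shape is $(\sqrt p+\sqrt q)^2$ \cite{Rost}, and by superadditivity it bounds the mean passage time. So $E_\omega G^*\le2(b+\delta_0)(l+1)$. By \eqref{e:gauss}, $P_\omega(G^*>\beta l+u)\le Ce^{-c(l+u)}$. For each $l$ there are at most $2l$ choices of the other endpoint. Sum over them and over $l$.
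\end{proof}

The straight path has $W^\theta\ge0$. So the supremum in \eqref{e:AF} is attained at an almost surely unique \emph{optimal} path $\gamma$, and
\begin{equation}\label{e:tail}
P_\omega\big(G(\gamma)+k(\gamma)>C|I|+u\big)\le Ce^{-cu},\qquad |I|\le F_I^\theta\le\beta|I|+C .
\end{equation}
For the optimal path $\gamma$ of $A_I(0)$ and $x\in I$, put $\ell_x=E_\omega\sum_j\xi_{(x,j)}\mathbf 1\{(x,j)\in\gamma\}$. The indicator of $\{z\in\gamma\}$ is nondecreasing in $\xi_z$, so
\begin{equation}\label{e:assoc}
P_\omega(z\in\gamma)\le E_\omega[\xi_z\mathbf 1\{z\in\gamma\}].
\end{equation}
Using $\gamma$ as a competitor in a second admissible environment $s'$, we obtain
\begin{equation}\label{e:local}
F_I(s')-F_I(s)\ge\sum_{x\in I}(s'_x-s_x)\ell_x,\qquad \ell_x\ge1,\qquad\sum_{x\in I}\ell_x\le C|I| .
\end{equation}
The last two bounds come from \eqref{e:assoc} and \eqref{e:tail}.

We shall cut paths in two ways.

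\emph{Splitting.} Let $\gamma$ cross $I=I_1\cup I_2$, where $I_1=[a,e]$ and $I_2=[e+1,d]$. Let $\gamma_1$ be the part before the first visit to column $e+1$, and $\gamma_2$ the part after the last visit to column $e$. Let $\gamma_0$ be the possibly empty part between them. Then $\gamma_i$ crosses $I_i$ for $i=1,2$, and $m(\gamma_0)=0$.

\emph{Extraction.} Let $\gamma$ go from column $a$ to column $d$, and let $[a',d']\subset[a,d]$. Stop $\gamma$ just before its first visit to column $d'+1$, if there is one. Then delete everything up to and including the last visit to column $a'-1$, if there is one. What remains crosses $[a',d']$. The parts removed have $m=a'-a$ and $m=d-d'$.

In both operations the parts are joined by forward steps.

\begin{lem}\label{l:crude}
Let $|I|\le n$.
\begin{enumerate}
\item[(a)] $P_\omega(|A^\theta_I(0)-F_I^\theta|>\sqrt n\log n)$ is negligible.
\item[(b)] If $I$ is the union of adjacent intervals $I_1,I_2$, then
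\[
0\le F_I^\theta-F_{I_1}^\theta-F_{I_2}^\theta\le C\sqrt n\log n .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) By \eqref{e:tail}, up to a negligible probability only paths with $k\le Cn$ matter. For each such $k$ apply \eqref{e:gauss} to the crossing paths with that value of $k$. Their maximal weight has mean $O(n)$, so it is within $\frac13\sqrt n\log n$ of a constant outside a negligible event. The same is then true of $A_I^\theta(0)$. Since $E_\omega A_I^\theta(0)^2\le Cn^2$, the constant is within $\frac13\sqrt n\log n+o(1)$ of $F_I^\theta$.

(b) Let $Y$ be the starting height of the optimal path for $A^\theta_{I_2}(0)$. Then $A^\theta_I(0)\ge A^\theta_{I_1}(Y)+A^\theta_{I_2}(0)$, and $Y$ is independent of the weights in $I_1$. Taking expectations gives the lower bound. For the upper bound, split the optimal path for $A^\theta_I(0)$ and apply \eqref{e:linear} to $\gamma_0$. Outside a negligible event,
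\[
A_I^\theta(0)\le\max_{-Cn\le y\le0}A^\theta_{I_1}(y)+\log^2n+A^\theta_{I_2}(0).
\]
Now apply (a) to each term.
\end{proof}

The sequence $e_m=E_PF^\theta_{[1,m]}$ is superadditive, so $\Lambda(\theta)=\lim e_m/m$ exists and
\begin{equation}\label{e:telescope}
0\le m\Lambda(\theta)-e_m=\sum_{i\ge0}2^{-i-1}\big(e_{2^{i+1}m}-2e_{2^im}\big).
\end{equation}
The function $\Lambda$ is defined on all of $(4b,\infty)$, and is convex and nonincreasing. For the values of $\theta$ under consideration, $1\le\Lambda(\theta)\le\beta$.

\begin{lem}\label{l:env}
If $|I|\le n$, then $P(|F^\theta_I-|I|\Lambda(\theta)|>C\sqrt n\log^3n)$ is negligible.
\end{lem}

\begin{proof}
Bisect $I$ repeatedly until only single sites remain. This writes $F_I^\theta$ as $\sum_{x\in I}s_x$ plus the errors of Lemma \ref{l:crude}(b), one for each bisection. At depth $i$ there are at most $2^i$ errors. They are independent under $P$ and lie in $[0,C\sqrt{n2^{-i}}\log n]$. By Hoeffding's inequality their sum is within $\sqrt n\log^2n$ of its mean outside a negligible event, and so is $\sum s_x$. There are $O(\log n)$ depths. Finally, \eqref{e:telescope} is at most $C\sqrt n\log n$ for $m\le n$.
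\end{proof}

The next estimate separates the two levels of fluctuation. Its proof is in the Appendix.

\begin{prop}\label{p:conc}
If $1\le s_x\le b$ for all $x$, $|I|\le n$ and $u\ge0$, then
\[
P_\omega\Big(|A_I(0)-F_I|>u\sqrt{n/\log n}\Big)\le Ce^{-cu}+Cn^{-c}.
\]
\end{prop}

\section{Fluctuations of the quenched mean crossing time}\label{s:mean}

We use a rough and a fine error scale,
\[
R_n=\sqrt n\log^4n,\qquad L_n=\sqrt{n/\log n}\,\log\log n=o(\sqrt n).
\]

\begin{prop}\label{p:add}
Outside an event of negligible $P$-probability, all adjacent intervals $I_1,I_2\subset[-n,n]$ satisfy
\[
0\le F_{I_1\cup I_2}-F_{I_1}-F_{I_2}\le CL_n .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:Z} assuming Proposition \ref{p:add}]
Let $|I|\le n$, and divide $I$ into $k$ consecutive intervals $I_i$. The variables $Z_{I_i}$ are independent. Proposition \ref{p:add}, the bound $F_I\le Cn$ and \eqref{e:telescope} give
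\begin{equation}\label{e:L4}
\Big\|Z_I-\sum_iZ_{I_i}\Big\|_{L^4(P)}\le CkL_n,\qquad |E_PZ_I|\le CL_n .
\end{equation}

\emph{The variance.} By \eqref{e:local}, raising one $s_x$ raises $F_I$ by at least the same amount. So $E_P[F_I\mid s_x]$ has variance at least $\Var_P(s_0)$. These conditional expectations, once centered, are orthogonal projections of $F_I$ on mutually orthogonal subspaces. This proves the lower bound in \eqref{e:sigma}, and in particular $L_n=o(\sigma_n)$. By \eqref{e:L4},
\begin{equation}\label{e:varadd}
\Big|\sigma_{|I|}-\Big(\sum_i\sigma_{|I_i|}^2\Big)^{1/2}\Big|\le CkL_n .
\end{equation}
It follows that $\sigma_m\le\sigma_n+CL_n$ for $m\le n$, and that $\sigma_{nt}^2/\sigma_n^2\to t$ for rational $t$. The first fact extends the second to all $t$. Also $\sigma_{2m}/\sqrt{2m}\le\sigma_m/\sqrt m+CL_{2m}/\sqrt{2m}$. Summing over powers of two gives the upper bound in \eqref{e:sigma}.

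\emph{Finite-dimensional distributions.} Let $K_n=\|Z_n-E_PZ_n\|_4/\sigma_n$, and let $K$ be the larger of $K_{\lfloor n/2\rfloor}$ and $K_{\lceil n/2\rceil}$. Cutting the interval in half gives
\[
K_n\le(1+o(1))\big(\tfrac12K^4+\tfrac32\big)^{1/4}+o(1).
\]
For $K\ge2$ and large $n$ the right side is less than $K$. So $(K_n)$ is bounded, and $\|Z_n\|_4\le C\sigma_n$.

For fixed $k$, \eqref{e:L4} shows that $Z_n/\sigma_n$ differs by $o(1)$ in $L^2$ from a standardized sum of $k$ i.i.d.\ variables. Their standardized fourth moments are bounded uniformly in $n$ and $k$. The Berry--Esseen bound, with $n\to\infty$ and then $k\to\infty$, shows that $Z_n/\sigma_n$ is asymptotically standard normal. Increments over disjoint intervals are asymptotically independent, again by \eqref{e:L4}.

\emph{Tightness.} We claim that for $u\ge1$
\begin{equation}\label{e:max}
P\Big(\max_{m\le n}|Z_m|>u\sigma_n\Big)\le Cu^{-4}+\pi_n,
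\end{equation}
where $\pi_n$ is negligible and does not depend on $u$. Let $\tau$ be the first $m$ with $|Z_m|>u\sigma_n$. The variable $Z_{[1-n,-m]}$ is independent of $\{\tau=m\}$, and has modulus at most $C\sigma_n$ with probability at least $1/2$. On the event of Proposition \ref{p:add}, $|Z_n-Z_m-Z_{[1-n,-m]}|\le CL_n$. Hence $\frac12P(\tau\le n)$ is at most $P(|Z_n|>(u-C)\sigma_n)$ plus a negligible term, and \eqref{e:max} follows.

On the same event, each increment $Z_m-Z_i$ with $i<m\le n$ is within $CL_n$ of $Z_{[1-m,-i]}$. Divide $[0,n]$ into $k$ equal blocks and apply \eqref{e:max} to each. The probability that $Z$ oscillates by more than $\varepsilon\sigma_n$ in some block has upper limit at most $Ck\cdot k^{-2}\varepsilon^{-4}$. This tends to $0$ as $k\to\infty$, which proves tightness with continuous limits.
\end{proof}

We turn to the proof of Proposition \ref{p:add}. Let
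\[
r=\lceil n/\log^{10}n\rceil,\qquad\text{so that}\qquad R_r\le L_n\quad\text{and}\quad R_n\le(n/r)R_r .
\]
Put $\psi(\delta)=\Lambda(\lambda+\delta)+\Lambda(\lambda-\delta)-2\Lambda(\lambda)$. This function is continuous, and $0\le\psi(\delta)\le C\delta$ on $[0,\delta_0]$. From now on $\delta=\delta(n)$ is the largest number in $(0,\delta_0]$ with $r\psi(\delta)\le5R_r$. Thus
\begin{equation}\label{e:dichotomy}
\delta=\delta_0\qquad\text{or}\qquad r\psi(\delta)=5R_r .
\end{equation}
Define a mesh and two slopes by
\[
w=\lfloor R_r/\delta\rfloor,\qquad \alpha^+=\frac{\Lambda(\lambda)-\Lambda(\lambda+\delta)}\delta,\qquad\alpha^-=\frac{\Lambda(\lambda-\delta)-\Lambda(\lambda)}\delta .
\]
Then $\alpha^--\alpha^+=\psi(\delta)/\delta$, and $R_r/(2\delta)\le w\le Cr$ by \eqref{e:dichotomy}. Let
\[
\Theta_n=\{\lambda,\ \lambda\pm\delta,\ \lambda\pm2\delta,\ \lambda\pm1/\log n\},\qquad\cB=[-n,n]\times[-n^2,n^2].
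\]
For $m\in\Z$ write $R(m)=R_r$ if $m\le3r$, and $R(m)=R_n$ otherwise.

Call $\omega$ \emph{good} if $1\le s_x\le b$ for all $x$, and
\[
|F_I^\theta-|I|\Lambda(\theta)|\le R(|I|)/4\qquad\text{for all }I\subset[-n,n],\ \theta\in\Theta_n .
\]
By Lemma \ref{l:env}, applied at the scales $2n+1$ and $3r$, the environment is good outside a negligible event. Let $\cG$ be the event that \eqref{e:linear} holds with $u=\log^2n$ for all paths that start or end in $\cB$, and that
\begin{equation}\label{e:G}
|A_I^\theta(y)-|I|\Lambda(\theta)|\le R(|I|)/2\qquad\text{for all }I\subset[-n,n],\ |y|\le n^2,\ \theta\in\Theta_n .
\end{equation}
For good $\omega$, $P_\omega(\cG^c)$ is negligible by Lemmas \ref{l:linear} and \ref{l:crude}(a).

Define the \emph{deficit} of a path by $D(\gamma)=m(\gamma)\Lambda-W(\gamma)$. Let $\ual=-\Lambda'(\lambda+)$ and $\oal=-\Lambda'(\lambda-)$, so that $0\le\ual\le\oal$.

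\begin{lem}\label{l:slope}
On $\cG$, every path in $\cB$ satisfies
\begin{equation}\label{e:anypath}
W^\theta\le m\Lambda(\theta)+R(m),\qquad\theta\in\Theta_n .
\end{equation}
If such a path has deficit at most $5R_n$, then each of its subpaths has deficit at most $7R_n$ and satisfies
\begin{gather}
|k-\alpha^+m|\le Cwn/r,\label{e:window}\\
\ual m-o(n)\le k\le\oal m+o(n),\label{e:slope}
\end{gather}
where the $o(n)$ terms are deterministic.
\end{lem}

\begin{proof}
If $m\le0$, then \eqref{e:anypath} follows from \eqref{e:linear}, because $\Lambda(\theta)\le\beta$. If $m\ge1$, extract a path that crosses the interval between the first and last columns. Apply \eqref{e:G} to it, and \eqref{e:linear} to the two parts removed, which have $m=0$.

Deficits add when paths are joined by a forward step. A backward step adds a further $\lambda-2\Lambda\ge0$. Every deficit is at least $-R_n$ by \eqref{e:anypath}, and this gives the bound for subpaths.

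Since $W^{\lambda\pm\delta}=m\Lambda-D\mp\delta k$, inequality \eqref{e:anypath} yields
\[
\alpha^+m-(D+R_n)/\delta\le k\le\alpha^-m+(D+R_n)/\delta .
\]
Thus $|k-\alpha^+m|\le(|m|\psi(\delta)+8R_n)/\delta\le C(n/r)R_r/\delta$, which is \eqref{e:window}. The same computation with $1/\log n$ in place of $\delta$ gives \eqref{e:slope}.
\end{proof}

By \eqref{e:window}, a path with small deficit and a given endpoint meets each column in a window made of $O(n/r)$ cells of length $w$. The key lemma says that within a cell, $A_I$ cannot much exceed its values at the two ends.

\begin{lem}\label{l:roof}
On $\cG$ the following holds. If $I\subset[-n,n]$, $|I|\ge r$, and $-n^2\le y_1\le y\le y_2=y_1+w\le n^2$, then
\[
A_I(y)\le\max\{A_I(y_1),A_I(y_2)\}+CR_r .
\]
\end{lem}

\begin{proof}
Appending a backward and a forward step to a path shows that
\begin{equation}\label{e:lip}
A_I(y+1)\ge A_I(y)-\lambda .
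\end{equation}
If $\delta=\delta_0$, then $w\le CR_r$ and the lemma follows. So assume that $r\psi(\delta)=5R_r$.

Let $I'$ consist of the last $r$ columns of $I$. Let $\gamma^+$ be optimal for $A^{\lambda+2\delta}_{I'}(y_1)$ and $\gamma^-$ for $A^{\lambda-2\delta}_{I'}(y_2)$, and put $k^\pm=k(\gamma^\pm)$. Using $\gamma^\pm$ as competitors at the parameters $\lambda\pm\delta$, and then \eqref{e:G} and convexity of $\Lambda$, we get
\begin{align*}
\delta k^+&\le A_{I'}^{\lambda+\delta}(y_1)-A_{I'}^{\lambda+2\delta}(y_1)\le r\delta\alpha^++R_r,\\
\delta k^-&\ge A_{I'}^{\lambda-2\delta}(y_2)-A_{I'}^{\lambda-\delta}(y_2)\ge r\delta\alpha^--R_r .
\end{align*}
Hence $k^--k^+\ge3R_r/\delta\ge w$. In other words, $\gamma^-$ starts no higher than $\gamma^+$.

Let $\gamma$ be optimal for $A_I(y)$, and let $\gamma'$ be its part from its last visit to the first column of $I'$. At least one of two cases occurs. Either $\gamma^-$ starts no higher and ends no lower than $\gamma'$, or $\gamma'$ starts no higher and ends no lower than $\gamma^+$.

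Two paths that cross $I'$ and are ordered in this way share a vertex. To see this, use $x+2j$ as time. It increases by one at each step, while the column changes by $\pm1$. The time interval of one path contains that of the other. The difference of their columns is even, and has opposite weak signs at the two ends of the shorter interval. So it vanishes somewhere.

Thus $\gamma'$ meets a path $\gamma^*\in\{\gamma^+,\gamma^-\}$. Let $\theta$ and $y^*$ be the parameter and the final height of $\gamma^*$. Exchange the parts of $\gamma$ and $\gamma^*$ that follow a common vertex. This produces a path that crosses $I$ and ends at height $y^*$, and a path that crosses $I'$ and ends at height $y$. The total weight $G$ is unchanged, and $y^*-y$ backward steps are transferred from the second path to the first. Therefore
\[
A_I(y^*)+A_{I'}^\theta(y)\ge A_I(y)+A_{I'}^\theta(y^*)+(\theta-\lambda)(y^*-y).
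\]
By \eqref{e:G}, $A_I(y)\le A_I(y^*)+R_r+2\delta w\le A_I(y^*)+3R_r$.
\end{proof}

\begin{lem}\label{l:master}
Let $\omega$ be good and fix a vertex $z_0\in[-n,n]^2$. There is an event $\cG(z_0)\subset\cG$, of $P_\omega$-probability at least $1-(\log n)^{-20}$, on which the following holds. Let $\gamma$ be a path in $\cB$ that ends at $z_0$ and has $D(\gamma)\le5R_n$. If an initial segment $\gamma'$ of $\gamma$ goes from column $a$ to column $d\ge a$, then
\[
W(\gamma')\le F_{[a,d]}+CL_n .
\]
\end{lem}

\begin{proof}
Write $z_0=(x_0,y_0)$. Consider the triples $(a',d',y)$ in which $a'<d'$ are multiples of $r$ in $[-n,n]$, and $y$ is a multiple of $w$ with
\begin{equation}\label{e:tube}
|y_0-y-\alpha^+(x_0-d')|\le C'wn/r .
\end{equation}
Here $C'$ exceeds the constant in \eqref{e:window} by one. There are at most $C(n/r)^3\le C\log^{30}n$ such triples, and all have $|y|\le Cn$. Let $\cG(z_0)$ be the event that $\cG$ occurs and that $A_{[a',d']}(y)\le F_{[a',d']}+CL_n$ for every triple. Proposition \ref{p:conc}, with $u$ a large multiple of $\log\log n$, gives the required probability.

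If $d-a<3r$, the conclusion follows from \eqref{e:anypath} and goodness. Otherwise choose multiples $a',d'$ of $r$ with $a<a'\le a+r$ and $d-r\le d'<d$. Extract from $\gamma'$ a path $\gamma''$ that crosses $[a',d']$, and let $y$ be its final height. The part of $\gamma$ after $\gamma''$ has $m=x_0-d'$ and $k=y_0-y$. By \eqref{e:window}, both ends of a mesh cell containing $y$ satisfy \eqref{e:tube}. Lemma \ref{l:roof} gives
\[
W(\gamma'')\le A_{[a',d']}(y)\le F_{[a',d']}+CL_n .
\]
By \eqref{e:anypath} and goodness, the two parts removed from $\gamma'$ have $W$ at most $F_{[a,a'-1]}+2R_r$ and $F_{[d'+1,d]}+2R_r$. Add the three bounds and use superadditivity of $F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:add}]
Let $\omega$ be good and $I=I_1\cup I_2=[a,d]$, with $I_1$ on the left. On $\cG((d,0))$ the optimal path for $A_I(0)$ lies in $\cB$ and has deficit at most $R_n$. Split it. Apply Lemma \ref{l:master} to $\gamma_1$ and \eqref{e:linear} to $\gamma_0$, to get
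\[
A_I(0)\le F_{I_1}+CL_n+A_{I_2}(0).
\]
By Proposition \ref{p:conc}, with positive $P_\omega$-probability this holds together with $A_I(0)\ge F_I-L_n$ and $A_{I_2}(0)\le F_{I_2}+L_n$. The resulting inequality involves only $\omega$, and is the upper bound claimed. The lower bound is in Lemma \ref{l:crude}(b).
\end{proof}

\section{Fluctuations of the current}\label{s:current}

Let $\cD=\{(x,j):x\ge X_j\}$. For $(x,j)\in\cD$ let $T(x,j)$ be the time at which particle $j$ jumps from $x$ to $x+1$, and put $T=0$ off $\cD$. As usual \cite{Sep99,BB}, the process can be constructed from the recursion
\[
T(x,j)=\max\{T(x-1,j),T(x+1,j-1)\}+s_x\xi_{(x,j)},\qquad(x,j)\in\cD .
\]
With $T_N=T(0,N)$ we have $\{J_t\ge N\}=\{T_N\le t\}$ for $N\ge1$, and
\[
T_N=\max\{G(\gamma):\gamma\subset\cD\text{ ends at }(0,N)\}.
\]
A path that enters $\cD$ stays there. The vertices of the paths in this maximum satisfy $j\le N$, $x+j\le N$ and $x\ge X_j$. By Assumption \ref{a:init} they lie in $[-n,n]^2$, where $n=\lceil KN\rceil$ and $K\ge2/\rho$ is a large constant.

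We write $o_\PP(a_N)$ for a variable which, divided by $a_N$, tends to $0$ in $\PP$-probability.

\begin{prop}\label{p:T}
Let $\lambda>4b$, and let Assumptions \ref{a:env} and \ref{a:init} hold with $\rho=\Lambda(\lambda)/\lambda$. Put $\kappa_1=1/(\rho+\oal)$ and $\kappa_2=1/(\rho+\ual)$.
\begin{enumerate}
\item[(a)] $\PP(|T_N-\lambda N|>3R_n)$ is negligible.
\item[(b)] $\PP(|T_N-\lambda N|>\max_{m\le n}|Z_m|+CL_n)\le C(\log n)^{-20}$.
\item[(c)] $T_N=\lambda N+Z^*(\kappa_1N,\kappa_2N)+o_\PP(\sigma_N)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:J} assuming Proposition \ref{p:T}]
We first identify the flux. The map $\theta\mapsto\Lambda(\theta)/\theta$ is continuous and strictly decreasing on $(4b,\infty)$. Its range is an interval $(0,\rho_c)$, and $\rho_c\le1/2$ because $\Lambda(\lambda)\le\beta<\lambda/2$. Part (a) gives
\begin{equation}\label{e:flux}
f(\Lambda(\theta)/\theta)=1/\theta,\qquad\theta>4b .
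\end{equation}
By continuity, symmetry and concavity, $f\ge1/(4b)$ on $[\rho_c,1-\rho_c]$. So Assumption \ref{a:dens} forces $\rho<\rho_c$, and then $\rho=\Lambda(\lambda)/\lambda$ for $\lambda=1/f(\rho)$. Differentiating \eqref{e:flux} from each side gives $v_i=\kappa_i/\lambda>0$.

Put
\[
V_t=\frac{J_t-t/\lambda}{\sigma_t},\qquad U_t=-\frac{Z^*(v_1t,v_2t)}{\lambda\sigma_t}.
\]
For fixed $u\in\mathbb R$ let $N=\lceil t/\lambda+u\sigma_t\rceil$, so that $\{V_t\ge u\}=\{T_N\le t\}$. We have $\kappa_iN=v_it+o(t)$. Part (c) and Theorem \ref{t:Z} give
\[
\frac{T_N-t}{\lambda\sigma_t}=u-U_t+o_\PP(1).
\]
So for each $\varepsilon>0$, the events $\{V_t\ge u,\,U_t\le u-\varepsilon\}$ and $\{V_t<u,\,U_t\ge u+\varepsilon\}$ have probabilities that tend to $0$. Since $U_t$ is tight, a finite grid of values of $u$ shows that $V_t-U_t\to0$ in probability.

It remains to bound $U_t$ and $V_t$ in $L^3$. For $U_t$ use \eqref{e:max} and $|Z_m|\le Cm$. If $1\le u\le\log^5t$ and $|V_t|>u$, then $|T_N-\lambda N|\ge\lambda(u\sigma_t-1)$ for one of the two values $N=\lceil t/\lambda\pm u\sigma_t\rceil$. By (b) and \eqref{e:max} this has probability at most $Cu^{-4}+C(\log t)^{-20}\le Cu^{-4}$. For $u=\log^5t$ the probability is negligible, by (a). Finally, $J_t$ is stochastically dominated by a Poisson variable of mean $t$. Hence $\EE|V_t|^3$ is bounded for large $t$.
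\end{proof}

The next lemma is needed only when $\ual<\oal$.

\begin{lem}\label{l:extreme}
Let $I=I(n)\subset[-n,0]$ and $\alpha\in\{\ual,\oal\}$. There is a path $\gamma$ that crosses $I$, ends at height $0$, is determined by the weights in the columns of $I$, and satisfies
\[
W(\gamma)\ge F_I-o_\PP(\sqrt n),\qquad k(\gamma)=\alpha|I|+o_\PP(n).
\]
\end{lem}

\begin{proof}
Choose $h=h(n)$ with $L_n\ll hn\ll\sqrt n$, and let $\gamma^\pm$ be optimal for $A_I^{\lambda\pm h}(0)$. By \eqref{e:tail}, the optimal paths for $\lambda$ and $\lambda\pm h$ have $k\le Cn$ outside a negligible event. So $W(\gamma^\pm)\ge A_I(0)-Chn\ge F_I-o_\PP(\sqrt n)$. By \eqref{e:slope}, with probability tending to one both $k(\gamma^\pm)$ lie between $\ual|I|-o(n)$ and $\oal|I|+o(n)$. On the other hand,
\[
hk(\gamma^+)\le A_I(0)-A_I^{\lambda+h}(0),\qquad hk(\gamma^-)\ge A_I^{\lambda-h}(0)-A_I(0).
\]
Take expectations. The second bound in \eqref{e:L4} is locally uniform in $\lambda$, so convexity of $\Lambda$ gives
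\[
\EE k(\gamma^+)\le\ual|I|+CL_n/h,\qquad\EE k(\gamma^-)\ge\oal|I|-CL_n/h .
\]
Here $L_n/h=o(n)$, and $k(\gamma^\pm)/n$ is uniformly integrable by \eqref{e:tail}. Thus $\gamma^+$ serves for $\ual$ and $\gamma^-$ for $\oal$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:T}]
Call a path an \emph{entrance path} if it lies in $\cD$, ends at $(0,N)$, and starts at a vertex with at least one of its two predecessors outside $\cD$. Such a vertex $(x,j)$ has $|x+j/\rho|\le C$. Since $\lambda\rho=\Lambda$, an entrance path satisfies
\begin{equation}\label{e:entrance}
k=N-\rho m+O(1),\qquad G=W+\lambda k=\lambda N-D+O(1).
\end{equation}
The path $\gamma$ that attains $T_N$ is an entrance path.

Let $\gamma^*$ be any path that crosses $[-n,0]$ and ends at $(0,N)$. It starts outside $\cD$, because $-n<X_N$. So it consists of a part $\gamma_1$ outside $\cD$ followed by an entrance path $\gamma_2$. Let $-m^*$ be the column in which $\gamma_1$ ends. Then $|m^*-m(\gamma_2)|\le2$.

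(a) Let $\omega$ be good, work on $\cG$, and take $\gamma^*$ optimal for $A_{[-n,0]}(N)$. It lies in $\cB$, and $D(\gamma^*)\le R_n/2$. As in Lemma \ref{l:slope}, $D(\gamma_2)\le3R_n/2$. Since $G(\gamma)\ge G(\gamma_2)$, \eqref{e:entrance} gives $D(\gamma)\le2R_n$. Also $D(\gamma)\ge-R_n$. Now (a) follows from \eqref{e:entrance}.

(b) By \eqref{e:slope} and \eqref{e:entrance},
\begin{equation}\label{e:exit}
\kappa_1N-o(N)\le m(\gamma),\,m^*\le\kappa_2N+o(N).
\end{equation}
In particular both numbers lie in $[1,n]$. Work on $\cG((0,N))$. Lemma \ref{l:master}, applied to the whole of $\gamma$, gives
\begin{equation}\label{e:upper}
T_N-\lambda N\le W(\gamma)-m(\gamma)\Lambda+C\le Z_{m(\gamma)}+CL_n .
\end{equation}
For a lower bound, let $\gamma^*$ be any crossing path as above that lies in $\cB$ and has deficit at most $5R_n$. Put $\eta=F_{[-n,0]}-W(\gamma^*)$. Lemma \ref{l:master}, applied to $\gamma_1$, and superadditivity give
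\[
W(\gamma_2)\ge W(\gamma^*)-W(\gamma_1)\ge F_{[-n,0]}-F_{[-n,-m^*]}-\eta-CL_n\ge F_{[1-m^*,0]}-\eta-CL_n .
\]
Hence, by \eqref{e:entrance},
\begin{equation}\label{e:lower}
T_N-\lambda N\ge Z_{m^*}-\eta-CL_n .
\end{equation}
For the optimal $\gamma^*$, Proposition \ref{p:conc} shows that $\eta\le CL_n$ with probability at least $1-(\log n)^{-20}$. This proves (b).

(c) The upper bound follows from \eqref{e:exit}, \eqref{e:upper} and Theorem \ref{t:Z}. If $\kappa_1=\kappa_2$, the lower bound follows in the same way from \eqref{e:lower}.

Suppose that $\kappa_1<\kappa_2$, and fix $\kappa\in(\kappa_1,\kappa_2)$. Then $\ual\kappa<1-\rho\kappa<\oal\kappa$, so there is $\mu\in(0,\kappa)$ with
\[
\oal\mu+\ual(\kappa-\mu)=1-\rho\kappa .
\]
Let $M=\lfloor\mu N\rfloor$. Take the path of Lemma \ref{l:extreme} across $[1-M,0]$ with slope $\oal$, constructed so as to end at height $N$. Precede it by the path across $[-n,-M]$ with slope $\ual$, constructed so as to end at the starting height of the first path. That height is independent of the weights in $[-n,-M]$, so the lemma applies. By Proposition \ref{p:add}, the combined path $\gamma^*$ has $\eta\le o_\PP(\sqrt n)$. With probability tending to one it lies in $\cB$ and has deficit at most $5R_n$.

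Each of the two paths has an extreme slope. If we cut one of them in two and apply \eqref{e:slope} to both pieces, we see that each piece has that same slope, up to an error $o_\PP(n)$ in $k$ that is uniform over the cut. Consequently $m=m(\gamma_2)$ satisfies
\[
N-\rho m=\oal\min(m,M)+\ual(m-M)^++o_\PP(N).
\]
The left side is strictly decreasing in $m$ and the main term on the right is nondecreasing, so $m=\kappa N+o_\PP(N)$. By \eqref{e:lower} and Theorem \ref{t:Z},
\[
T_N-\lambda N\ge Z_{\lfloor\kappa N\rfloor}-o_\PP(\sigma_N).
\]
Use this for the values of $\kappa$ in a fine finite grid. Since the limit in Theorem \ref{t:Z} is continuous, (c) follows.
\end{proof}

\appendix
\section{Subdiffusive concentration of the crossing time}

We prove Proposition \ref{p:conc}. It suffices to treat $|I|=n$. Indeed, lengths between $\sqrt n$ and $n$ then follow by changing the constants, and shorter lengths are covered by Lemma \ref{l:crude}(a). We use Talagrand's inequality \cite{Tal} in its Gaussian form \cite{CL}: for a Lipschitz or Sobolev function $H$ of finitely many independent standard Gaussian variables,
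\begin{equation}\label{e:tal}
\Var H\le C\sum_i\frac{\|\partial_iH\|_2^2}{1+\log(\|\partial_iH\|_2/\|\partial_iH\|_1)},
\end{equation}
with a universal constant $C$.

\emph{Columns with large $\ell_x$.} Let $S=\{x\in I:\ell_x>n^{1/8}\}$. By \eqref{e:local}, $|S|\le Cn^{7/8}$. The environment $s'=s+\delta_0\mathbf 1_S$ is admissible. Bisect $I$ repeatedly until the blocks have length of order $h=n^{1/12}$. By Lemma \ref{l:crude}(b), in each of the environments $s$ and $s'$, the sum of $F$ over the blocks is within $Cnh^{-1/2}\log n$ of $F_I$. The two sums differ only in the blocks that meet $S$, and each such block contributes at most $Ch$. So by \eqref{e:local},
\begin{equation}\label{e:heavy}
\sum_{x\in S}\ell_x\le C\big(nh^{-1/2}\log n+h|S|\big)\le Cn^{24/25}.
\end{equation}

\emph{Averaging.} Let $q=\lceil n^{1/4}\rceil$ and $\bar A=q^{-1}\sum_{y=1}^qA_I(y)$. The difference $A_I(y)-A_I(0)$ has mean zero, and is at least $-\lambda y$ by \eqref{e:lip}. So $E_\omega|\bar A-A_I(0)|\le2\lambda q$, and
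\begin{equation}\label{e:avg}
P_\omega\big(|\bar A-A_I(0)|>n^{1/3}\big)\le Cn^{-1/12}.
\end{equation}

Regard $\bar A$ as a function of the coordinates $g_i$ of the vectors $g_z$. Let $\gamma_y$ be the optimal path for $A_I(y)$. If $g_i$ belongs to the vertex $z$ in column $x$, then $|\partial_iA_I(y)|=s_x|g_i|\mathbf 1\{z\in\gamma_y\}$. Use $|g_i|\le1+\xi_z$, \eqref{e:assoc} and stationarity in $y$. We obtain
\begin{equation}\label{e:infl}
\|\partial_i\bar A\|_1\le C\ell_x/q,\qquad\sum_{i\text{ in column }x}\big(\|\partial_i\bar A\|_1+\|\partial_i\bar A\|_2^2\big)\le C\ell_x .
\end{equation}
Also $|\nabla\bar A|^2\le q^{-1}\sum_y2b\,G(\gamma_y)$. By \eqref{e:tail}, every event $\mathcal E$ therefore satisfies
\begin{equation}\label{e:grad}
E_\omega\big[\mathbf 1_{\mathcal E}|\nabla\bar A|^2\big]\le CnP_\omega(\mathcal E)+C .
\end{equation}

\emph{A variance bound.} Let $H=\phi(\bar A)$, where $\phi$ is piecewise linear and $|\phi'|\le1$. The $i$th term of \eqref{e:tal} is always at most $\|\partial_iH\|_2^2$. By considering whether $\|\partial_iH\|_2\ge n^{1/32}\|\partial_iH\|_1$, we see that it is also at most
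\[
\frac{32}{\log n}\|\partial_iH\|_2^2+n^{1/16}\|\partial_iH\|_1^2 .
\]
Use the first bound in the columns of $S$, together with \eqref{e:heavy} and \eqref{e:infl}. Use the second in the other columns, where \eqref{e:infl} gives $\sum_i\|\partial_iH\|_1^2\le Cn^{-1/8}\cdot n$. The result is
\begin{equation}\label{e:varphi}
\Var_\omega\phi(\bar A)\le\frac C{\log n}E_\omega\big[\phi'(\bar A)^2|\nabla\bar A|^2\big]+Cn^{24/25}.
\end{equation}
Strictly speaking, \eqref{e:tal} is applied after restricting to paths with at most $k_0$ backward steps, which leaves finitely many variables, and then $k_0\to\infty$. The restricted optimal paths obey \eqref{e:tail} and eventually coincide with the unrestricted ones. So the functions and their gradients converge in $L^2$.

\emph{Tails.} Let $a_0$ be a median of $\bar A$. For $a\ge a_0$ and $t>0$ take $\phi(x)=\min\{(x-a)^+,t\}$. Then $\Var_\omega\phi(\bar A)\ge\frac12t^2P_\omega(\bar A\ge a+t)$. Choose $t=C_0\sqrt{n/\log n}$ with $C_0$ large. Inequalities \eqref{e:grad} and \eqref{e:varphi} give
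\[
P_\omega(\bar A\ge a+t)\le\tfrac12P_\omega(\bar A>a)+Cn^{-1/26}.
\]
Iterating, $P_\omega(\bar A\ge a_0+jt)\le2^{-j}+Cn^{-1/26}$ for all $j\ge1$. The lower tail is treated in the same way. Finally, \eqref{e:varphi} with $\phi(x)=x$ shows that the mean $F_I$ of $\bar A$ is within $C\sqrt{n/\log n}$ of $a_0$. Together with \eqref{e:avg}, this proves Proposition \ref{p:conc}. \qed

\end{document}
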